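\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Classification of simple nuclear $C^*$-algebras\\
relative to a completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

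\begin{document}
\maketitle

\begin{abstract}
We attach to every non-elementary simple $C^*$-algebra $A$ a canonical
completion $\wh A$. We prove that two stable separable nuclear such
algebras are isomorphic if and only if there is an isomorphism of their
completions which is compatible with a $KK$-equivalence. Nothing is
assumed about $\cZ$-stability, comparison, stable rank, traces or the
UCT. The completion vanishes for purely infinite algebras, and for
unital finite classifiable algebras it carries exactly the information
in the trace simplex. For every separable simple nuclear $A$ which is
neither elementary nor purely infinite, any nuclear $KK$-type can be
added to that of $A$ without changing $\wh A$.
\end{abstract}

\section{Introduction}

Matui \cite{M} classified unital monomorphisms from AH algebras, and
from certain simple algebras, into a large class of simple
$\cZ$-stable $C^*$-algebras. His invariant consists of $KL$, traces and
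a secondary invariant $\Theta$. Behind this work stands Elliott's
problem of deciding when two separable simple nuclear $C^*$-algebras
are isomorphic. In this paper we study both problems with no
regularity hypothesis on the algebras.

The regular case is now well understood. Purely infinite algebras are
classified by the Kirchberg--Phillips theorem (see \cite{R}). Unital
finite $\cZ$-stable algebras satisfying the UCT are classified by
$K$-theory and traces \cite{GLN,EGLN,TWW}. Carri\'on, Gabe,
Schafhauser, Tikuisis and White \cite{CGSTW} classified embeddings
into these algebras. Without the UCT, Schafhauser \cite{S24} showed
that a unital embedding between simple nuclear $\cZ$-stable algebras
which is invertible on $KK$-theory and traces is approximately
unitarily equivalent to an isomorphism. Hua and White \cite{HW}
obtained uniqueness theorems for II$_1$ factor targets. On the finite
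side these results depend on comparison by traces, and for simple
nuclear algebras strict comparison implies $\cZ$-stability \cite{O}.

Outside this class there are algebras of higher stable rank \cite{V},
algebras with both finite and infinite projections \cite{R03}, and
non-isomorphic algebras with the same $K$-theory and traces \cite{T}.
Even unital embeddings of $\cZ$ need not be unique \cite{Pa}. The
isomorphism theorems known to us concern special families, such as
Villadsen algebras of the first type \cite{ELN}.

Our main result applies to all non-elementary separable simple nuclear
$C^*$-algebras. We construct a canonical map $\iota_A:A\to\wh A$ and
prove, for stable $A$ and $B$, that $A\cong B$ if and only if there
are an isomorphism $\theta:\wh A\to\wh B$ and an invertible
$\kappa\in KK(A,B)$ with
\[
[\iota_B]\circ\kappa=[\theta\circ\iota_A]\quad\text{in }KK(A,\wh B)
\]
(Theorem \ref{main}). If $A$ is not purely infinite, $\wh A$ is the
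largest algebra containing $A$ as a large subalgebra, in a slight
variant of the sense of Phillips \cite{Ph}. Thus the theorem says that
the nuclear large subalgebras of any simple $C^*$-algebra are
classified by $KK$-theory (Theorem \ref{large}). It rests on existence
and uniqueness theorems for monomorphisms into simple algebras which
need be neither nuclear nor regular (Theorem \ref{hom}).

Two further results describe how much the completion forgets. Unital
finite classifiable algebras have isomorphic completions exactly when
they have the same trace simplex (Theorem \ref{traces}). In general,
if $A$ is not purely infinite and $X$ is separable and nuclear, then
$\wh A$ is also the completion of a simple nuclear algebra
$KK$-equivalent to $A\oplus X$ (Theorem \ref{range}).

The scheme of classifying lifts through an extension is due to
Schafhauser \cite{S20} and to \cite{CGSTW}; Bouwen and Gabe \cite{BG}
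adapted it to a different kernel. We use Szab\'o's $KK$-uniqueness
theorem \cite{Sz}, and the left inverse argument in Section 5 comes
from \cite{S24}. What is new is the extension. A sequence is declared
negligible if it is small in norm off a Cuntz-small element which is
\emph{fixed along the sequence}. What is left of a non-negligible
element after removing this fixed element still dominates a fixed
non-zero element, and this replaces comparison and cancellation. The
completion is therefore analogous to the Riemann integrable functions,
or to finitary isomorphism in ergodic theory \cite{KS}, rather than to
$L^\infty$.

We should say what is not achieved. The completion is itself a
$C^*$-algebra, and we reduce it to classical invariants only in the
purely infinite and the unital classifiable cases. The general
classification is up to stable isomorphism. The UCT problem is avoided
and not solved.

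Section 2 contains preliminaries, and Section 3 the construction of
$\wh A$. Homomorphisms are classified in Section 4 and algebras in
Section 5. Section 6 treats classifiable algebras, and Section 7 the
modification of $K$-theory.

\section{Preliminaries}

\subsection{Notations}
We write $\wt A$ for the forced unitization of $A$ and $\K$ for the
compact operators. We put $A_\infty=\ell^\infty(\N,A)/c_0(\N,A)$ and
regard $A$ as the constant sequences. A map $r:\N\to\N$ with
$r(n)\to\infty$ induces an endomorphism $r^*$ of $A_\infty$. Cuntz
subequivalence is written $\precsim$, with a subscript for the algebra
if necessary. We write $\phi\approx\psi$ for approximate unitary
equivalence by unitaries in the unitization. The entire $K$-group is
denoted by $\underline K(A)$.

\subsection{$KK$-theory and lifts}
For separable $D$ and arbitrary $E$, the group $KK(D,E)$ is the
inductive limit over the separable subalgebras of $E$
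(\cite[Appendix B]{CGSTW}). If $D$ is nuclear, every extension gives a
six-term exact sequence for $KK(D,\cdot)$.

Homomorphisms $\Phi,\Psi:D\to E$ which agree modulo an ideal $J$ define
a class $[\Phi,\Psi]\in KK(D,J)$. Its image in $KK(D,E)$ is
$[\Phi]-[\Psi]$, and $[\Phi,\Psi]+[\Psi,\Psi']=[\Phi,\Psi']$. Suppose
that $f_0,f_1:E\to E'$ agree modulo an ideal $J'$, that $c:B\to E$ is a
homomorphism with $B$ separable, and that $[\Phi]=[c]\circ\kappa$ for
some $\kappa\in KK(D,B)$. Taking the Kasparov product with the class of
$(f_0,f_1)$, restricted to a large separable subalgebra, we get
\begin{equation}\label{product}
[f_0\Phi,f_1\Phi]=[f_0c,f_1c]\circ\kappa\quad\text{in }KK(D,J').
\end{equation}

\begin{thm}\label{absorb}
Let $0\to J\to E\to D\to0$ be an extension of separable
$C^*$-algebras with $D$ nuclear. Suppose that $\overline{xJx^*}$ is
stable and full in $J$ for every $x\in\wt E\setminus J$.
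\begin{enumerate}
\item If its class in $KK^1(D,J)$ is zero, the extension splits.
\item For any splitting $\Phi$ and $\mu\in KK(D,J)$, there is a
splitting $\Phi'$ with $[\Phi',\Phi]=\mu$.
\item Splittings $\Phi,\Psi$ with $[\Phi,\Psi]=0$ are approximately
unitarily equivalent by unitaries in $1+J$.
\end{enumerate}
\end{thm}

Indeed, the unitized extension is purely large, so the extension is
absorbing by \cite{EK} (see \cite[Section 2]{G16}). This gives (1), and
splittings are absorbing representations by \cite{Th}. Then (2) is the
$KK$-existence theorem (\cite[Section 5]{CGSTW}) and (3) is
\cite[Theorem A]{Sz}.

\begin{thm}[{\cite[Theorem 4.3]{G20}}, applied to unitizations]
\label{repar}
Let $D$ be separable and let $\Phi:D\to B_\infty$ be a homomorphism
which is unitarily equivalent in $(\wt B)_\infty$ to $r^*\Phi$ for every
$r$. Then $\Phi=(\Ad u_n\circ\phi)_n$ for a homomorphism $\phi:D\to B$
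and unitaries $u_n\in\wt B$.
\end{thm}

\subsection{The algebras}
Let $\cS$ be the class of non-elementary simple $C^*$-algebras, and let
$\cS_0$ consist of those which are not purely infinite.

\begin{lem}\label{small}
Let $A\in\cS$.
\begin{enumerate}
\item Given $n\in\N$ and non-zero $a_1,\dots,a_m\in A_+$, every non-zero
hereditary subalgebra contains a non-zero $b\geq0$ with
$b\otimes1_n\precsim a_i$ for all $i$.
\item If $A\in\cS_0$, then no non-zero $h\in A_+$ satisfies
$h\precsim a$ for all non-zero $a\in A_+$.
\item If $A$ is separable, there are non-zero $b_k\in A_+$ such that
each non-zero $a\in A_+$ satisfies $b_k\precsim a$ for all large $k$.
We call such a sequence \emph{coinitial}.
\end{enumerate}
\end{lem}
\begin{proof}
(1) follows from simplicity and Glimm's lemma.

(2) Suppose $h$ has this property. For $x\in A_+$ and $\ep>0$ we have
$(x-\ep)_+\precsim h\otimes1_n$ for some $n$. By (1),
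$h\otimes1_n\precsim a$ for every non-zero $a$. So $A$ is purely
infinite.

(3) Let $(d_i)$ be dense in the positive elements of norm one, and
choose $b_k\precsim(d_i-1/2)_+$ for $i\leq k$.
\end{proof}

\section{Completions of simple $C^*$-algebras}

Let $A\in\cS$ be a subalgebra of a $C^*$-algebra $\Omega$, and let
$S\subset\Omega$ be a subspace. We define $[S]_A$ to be the set of
$x\in\Omega$ with the following property: for every $\ep>0$ and every
non-zero $a\in A_+$ there is $z\in A$ such that
\[
zz^*\precsim_Aa\quad\text{and}\quad\dist(x,S+z\Omega)<\ep.
\]
The sum $z_1\Omega+z_2\Omega$ lies in the closure of
$(z_1z_1^*+z_2z_2^*)\Omega$. By Lemma \ref{small}~(1) we may therefore
allow two such elements $z$ in place of one. It follows that $[S]_A$ is
a closed subspace and $[[S]_A]_A=[S]_A$. The space $[0]_A$ is a right
ideal of $\Omega$.

Suppose $AS\subset S$. Taking functions of $zz^*$, we see that
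$x\in[S]_A$ if and only if for all $\ep$ and $a$ there is a positive
contraction $g\in A$ with
\[
g\precsim_Aa\quad\text{and}\quad\dist((1-g)x,S)<\ep.
\]
In particular, membership of $[0]_A$ and of $[A]_A$ does not depend on
$\Omega$. For a positive contraction $g$ we also have
\begin{equation}\label{cut}
\lVert(1-g)x\rVert<\delta\ \Longrightarrow\
(x^*x-\delta^2)_+\precsim x^*(2g-g^2)x\precsim g.
\end{equation}
Hence $A\cap[0]_A=0$ if $A\in\cS_0$, by Lemma \ref{small}~(2). If $A$ is
purely infinite, then $A\subset[0]_A$.

\begin{df}
Let $A\subset C$ be algebras in $\cS$. We say that $A$ is \emph{large}
in $C$ if the following hold.
\begin{itemize}
\item[(L1)] For every non-zero $c\in C_+$ there is a non-zero
$a\in A_+$ with $a\precsim_Cc$.
\item[(L2)] $C\subset[A]_A$.
\end{itemize}
\end{df}

The large subalgebras of \cite{Ph}, and in particular the orbit
breaking subalgebras studied there, are large in this sense. By (L2),
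$AC$ spans a dense subspace of $C$, so $A$ contains an approximate unit
of $C$.

\begin{lem}\label{transfer}
Let $A$ be large in $C$ and let $C\subset\Omega$. Then $[S]_A=[S]_C$
for every subspace $S$, and $[A]_A=[C]_C$. Moreover $A\in\cS_0$ if and
only if $C\in\cS_0$, and $A\otimes\K$ is large in $C\otimes\K$.
\end{lem}
\begin{proof}
(L1) gives $[S]_A\subset[S]_C$. Conversely, let $z\in C$ and $a\in A_+$
satisfy $zz^*\precsim_Ca$, and let $w\in\Omega$. Then $zw$ can be
approximated by elements $va^{1/2}w'$ with $v\in C$ and $w'\in\Omega$.
By (L2), $v$ can be approximated by elements $a'+z'v'$ with
$a',z'\in A$, $v'\in C$ and $z'z'^*\precsim_Aa$. So $zw$ is close to
$a'a^{1/2}\Omega+z'\Omega$, and $a'aa'^*\precsim_Aa$. Thus
$[S]_C\subset[S]_A$. By (L2) we get $[C]_C=[C]_A=[A]_A$.

If $C$ is purely infinite, then $A\subset[0]_C=[0]_A$. If $A$ is purely
infinite, then $C\subset[A]_A=[0]_A=[0]_C$. This proves the third
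assertion. For the last one, (L1) is clear, and (L2) need only be
checked on the elements $c\otimes e_{ij}$.
\end{proof}

\begin{df}
For $A\in\cS$ we put
\[
E_A=\{x\in A_\infty\mid x,x^*\in[A]_A\},\qquad
N_A=\{x\in A_\infty\mid x,x^*\in[0]_A\}.
\]
The \emph{completion} of $A$ is $\wh A=E_A/N_A$. We write
$c_A:A\to E_A$ for the inclusion and $q:E_A\to\wh A$ for the quotient
map, and put $\iota_A=qc_A$.
\end{df}

If $x$ is close to $a+zw$ and $y$ is close enough to $a'+z'w'$, then
$xy$ is close to $aa'+(az')w'+zwy$. Hence $E_A$ is a $C^*$-algebra and
$N_A$ is an ideal of it. Since $r^*$ fixes $a$ and $z$, we have
\begin{equation}\label{invariant}
r^*(x)-x\in N_A\qquad\forall x\in E_A.
\end{equation}
If $A$ is purely infinite, then $\wh A=0$. Otherwise $\iota_A$ is
injective and we regard $A$ as a subalgebra of $\wh A$.

\begin{lem}\label{dominate}
Let $A\in\cS_0$.
\begin{enumerate}
\item For every positive $x\in E_A\setminus N_A$ there is a non-zero
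$h\in A_+$ with $h\precsim x$ in $C^*(A,x)$.
\item If $A\subset B\subset\wh A$ is an intermediate $C^*$-algebra, then
$B\in\cS_0$, $A$ is large in $B$, and $B$ is large in $\wh A$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) As $x\notin[0]_A$, there are $\delta>0$ and a non-zero $a_0\in A_+$
such that $\lVert(1-g)x\rVert\geq\delta$ for all positive contractions
$g\precsim_Aa_0$. As $x\in[A]_A$, we can choose such a $g$ and $a\in A$
so that $y=(1-g)x$ satisfies $\lVert y-a\rVert<\delta/10$. Then
$\lVert yy^*-aa^*\rVert<\lVert a\rVert^2/2$, and so
\[
0\neq h=(aa^*-\lVert a\rVert^2/2)_+\precsim yy^*\precsim x.
\]

(2) Applying $q$ to (1) gives (L1) for $A\subset B$, and (L2) is clear.
A non-zero ideal of $B$ meets $A$ by (L1), so contains $A$, and then
equals $B$ by (L2). Thus $B\in\cS$, and $B\in\cS_0$ by Lemma
\ref{transfer}. Finally $\wh A\subset[A]_A=[B]_B$, and (L1) for
$B\subset\wh A$ follows from (L1) for $A\subset\wh A$.
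\end{proof}

The next proposition shows that $\wh A$ contains every algebra in which
$A$ is large.

\begin{prop}\label{same}
Let $A\in\cS_0$ be separable and large in $C$. Then
$E_A=E_C\cap A_\infty$ and $N_A=N_C\cap A_\infty$, and the induced map
$\wh A\to\wh C$ is an isomorphism.
\end{prop}
\begin{proof}
The two equalities follow from Lemma \ref{transfer}. It remains to show
that the map has dense range.

Take $x\in E_C$, $\ep>0$ and a coinitial sequence $(b_k)$ in $A$. We
use $E_C\subset[A]_A$ first for $x$ and then for $x^*g_k$. This gives
$a_k\in A$ and positive contractions $g_k,h_k\precsim_Ab_k$ in $A$ with
\[
\lVert x-a_k-g_kxh_k\rVert<2^{-k}\ep.
\]
Put $G_k=g_1\cdots g_k$, $H_k=h_k\cdots h_1$, $G_0=H_0=1$ and
\[
y_n=\sum_{j=1}^nG_{j-1}a_jH_{j-1}\in A.
\]
Telescoping gives $\lVert x-y_n-G_nxH_n\rVert<\ep$. The same estimate,
started at $k+1$, shows that for $n>k$ we have $y_n-y_k=G_ktH_k$ with
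$t\in A$ and $\lVert t\rVert\leq2\lVert x\rVert+\ep$. So $y=(y_n)_n$
belongs to $y_k+G_kA_\infty H_k$ for every $k$. Since $G_kG_k^*$ and
$H_k^*H_k$ are Cuntz below $b_k$, we get $y\in E_A$.

Moreover $\dist(x-y,G_kC_\infty)\leq\ep$. By \eqref{cut}, the element
$w=q(x-y)$ satisfies $(w^*w-4\ep^2)_+\precsim b_k$ in $\wh C$ for all
$k$. By (L1) and Lemma \ref{dominate}, $(b_k)$ is coinitial in $\wh C$
and $\wh C\in\cS_0$. Lemma \ref{small}~(2) now gives
$\lVert w\rVert\leq2\ep$.
\end{proof}

\section{Homomorphisms into simple $C^*$-algebras}

Throughout this section $B\in\cS_0$ is separable and stable, and $D$ is
separable and nuclear. We do not assume that $B$ is nuclear. The
following lemma takes the place of strict comparison.

\begin{lem}\label{key}
For any positive $x\in\wt{E_B}\setminus N_B$ and any positive
$y\in N_B$, there is $v\in N_B$ with $v^*xv=y$.
\end{lem}
\begin{proof}
The algebra $B$ is non-unital and contains an approximate unit of
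$\wh B$. So $bxb\notin N_B$ for some $b\in B_+$, and we may assume
$x\in E_B$.

By Lemma \ref{dominate} and functional calculus, there is $t\in E_B$
such that $c_0=t^*xt$ is a positive contraction in $B$ acting as the
unit on a non-zero hereditary subalgebra of $B$. Let $(b_k)$ be
coinitial. By Lemma \ref{small}~(1) we can choose inductively non-zero
positive contractions $c_k\in B$ with
\[
c_{k-1}c_k=c_k\quad\text{and}\quad c_k\precsim b_k.
\]
Since $y^{1/2}\in[0]_B$, there are positive contractions
$g_k\precsim c_k$ in $B$ with $\lVert(1-g_k)y^{1/2}\rVert<1/k$. Choose
$t_k\in c_k^{1/2}B$ with $\lVert t_k^*t_k-g_k\rVert<1/k$.

Let $(y_n)_n$ represent $y^{1/2}$. If $k(n)$ tends to infinity slowly
enough, then $w=(t_{k(n)}y_n)_n$ satisfies $w^*w=y$. We have $c_jw=w$
for every $j$, so $w\in[0]_B$. Also $w^*\in y^{1/2}B_\infty\subset[0]_B$.
Thus $w\in N_B$, and $v=tw$ satisfies $v^*xv=w^*c_0w=y$.
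\end{proof}

By a \emph{lift} of $\theta:D\to\wh B$ we mean a homomorphism
$\Phi:D\to E_B$ with $q\Phi=\theta$.

\begin{prop}\label{lifts}
Let $\theta:D\to\wh B$ be a monomorphism.
\begin{enumerate}
\item If $\lambda\in KK(D,E_B)$ and $[q]\circ\lambda=[\theta]$, there is
a lift $\Phi$ with $[\Phi]=\lambda$.
\item For any lift $\Phi$ and $\mu\in KK(D,N_B)$, there is a lift
$\Phi'$ with $[\Phi',\Phi]=\mu$.
\item Lifts $\Phi,\Psi$ with $[\Phi,\Psi]=0$ in $KK(D,N_B)$ are
unitarily equivalent in $(\wt B)_\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
We claim that every separable subset of $q^{-1}(\theta(D))$ lies in a
separable subalgebra $E$ such that $q(E)=\theta(D)$ and Theorem
\ref{absorb} applies to $J=E\cap N_B$.

Start with a separable $E_1$ which contains the given subset and
satisfies $q(E_1)=\theta(D)$. Given $E_n$, take countable dense subsets
of $(\wt E_n)_+$ and of $(E_n\cap N_B)_+$, closed under
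$x\mapsto(x-\delta)_+$ for rational $\delta>0$. Form $E_{n+1}$ by
adjoining an element $v$ as in Lemma \ref{key} for each pair $(x,y)$
from these sets with $x\notin N_B$. Let $E$ be the closure of the
union. Then $J$ is the closure of $\bigcup_n(E_n\cap N_B)$. Since
$\lVert x-x'\rVert<\delta$ implies $(x'-\delta)_+\precsim x$, every
$y\in J_+$ is a limit of elements $v^*xv$ with $v\in J$, for each
positive $x\in\wt E\setminus J$.

Let $x\in\wt E\setminus J$ be positive and put $H=\overline{xJx}$. As
the elements $v^*x^2v$ are dense in $J_+$, the algebra $H$ is full.
Suppose that $e,y\in H_+$, $\lVert e\rVert\leq1$ and $ey=y$. Since
$x(1-e)^2x\notin J$, we can choose $v\in J$ so that $v^*x(1-e)^2xv$ is
close to $e$. Then $w=(1-e)xvy^{1/2}$ lies in $H$, $yw=0$, and $w^*w$ is
close to $y$. By the Hjelmborg--R\o rdam criterion \cite{HR}, $H$ is
stable. This proves the claim.

Choosing $E$ large enough, we obtain (2) from Theorem \ref{absorb}~(2).
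We obtain (3) from Theorem \ref{absorb}~(3) and a diagonal sequence
argument.

In (1), the boundary of $[\theta]$ in $KK^1(D,N_B)$ vanishes. So for
$E$ large enough the extension of $D$ by $J$ has class zero, and there
is a lift $\Phi_0$. By exactness, $\lambda-[\Phi_0]$ comes from
$KK(D,N_B)$. Now apply (2).
\end{proof}

\begin{thm}\label{hom}
Let $B\in\cS_0$ be separable and stable, and let $D$ be separable and
nuclear.
\begin{enumerate}
\item Let $\theta:D\to\wh B$ be a monomorphism and let
$\kappa\in KK(D,B)$ satisfy $[\iota_B]\circ\kappa=[\theta]$. Then
$\theta$ has a lift $\Phi$ with $[\Phi]=[c_B]\circ\kappa$. Every such
lift has the form $\Phi=(\Ad u_n\circ\phi)_n$, where $u_n\in\wt B$ are
unitaries and $\phi:D\to B$ is a monomorphism inducing the same map as
$\kappa$ on $\underline K$.
\item Monomorphisms $\phi,\psi:D\to B$ satisfy $\phi\approx\psi$ if and
only if there is a unitary $u\in(\wt B)_\infty$ such that
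$\Ad u\circ\phi$ and $\psi$ agree modulo $N_B$ and
$[\Ad u\circ\phi,\psi]=0$ in $KK(D,N_B)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The lift exists by Proposition \ref{lifts}~(1). By
\eqref{invariant}, $r^*\Phi$ is also a lift of $\theta$, and by
\eqref{product},
\[
[r^*\Phi,\Phi]=[r^*c_B,c_B]\circ\kappa=[c_B,c_B]\circ\kappa=0.
\]
Proposition \ref{lifts}~(3) and Theorem \ref{repar} give $\phi$ and
$u_n$. The last assertion holds because
$\underline K(B)\to\underline K(B_\infty)$ is injective.

(2) One direction is Proposition \ref{lifts}~(3) for
$\theta=\iota_B\psi$. For the other, take $u$ with
$\Ad u\circ\phi=\psi$.
\end{proof}

\begin{rem}
If $\Ad u\circ\phi$ and $\psi$ have the same class in $KK(D,E_B)$, then
the obstruction in (2) comes from $KK^1(D,\wh B)$. It plays the role of
the invariant $\Theta_{\phi,\psi}$ of \cite{M}.
\end{rem}

\section{Isomorphisms between simple nuclear $C^*$-algebras}

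When separable $A,B\in\cS_0$ are both large in $C$, we identify $\wh A$
and $\wh B$ with $\wh C$ by Proposition \ref{same}.

\begin{thm}\label{large}
Let $A,B\in\cS_0$ be separable, stable and nuclear, and let both be
large in $C$. Suppose that $\kappa\in KK(A,B)$ is invertible and that
$[\iota_B]\circ\kappa=[\iota_A]$ in $KK(A,\wh C)$. Then there is an
isomorphism $A\to B$ inducing the same map as $\kappa$ on
$\underline K$.
\end{thm}
\begin{proof}
Note that $[\iota_A]\circ\kappa^{-1}=[\iota_B]$. Call a lift
$\Phi:A\to E_B$ of $\iota_A$ \emph{good} if $[\Phi]=[c_B]\circ\kappa$.
Call a lift $\Psi:B\to E_A$ of $\iota_B$ good if
$[\Psi]=[c_A]\circ\kappa^{-1}$. By Theorem \ref{hom}, good lifts exist,
and each is represented by unitary conjugates of a single monomorphism.
Fix a good lift $\Phi=(\Ad u_n\circ\phi)_n$.

Let $\Psi=(\psi_n)_n$ be a good lift represented in this way. Define
$\wt\Psi:B_\infty\to A_\infty$ by $\wt\Psi((x_n)_n)=(\psi_n(x_n))_n$. We
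first show that
\begin{equation}\label{over}
\wt\Psi(x)-x\in N_C\qquad\forall x\in E_B.
\end{equation}
Approximate $x$ by $b+zw$, where $b,z\in B$, $w\in B_\infty$, and
$zz^*$ is Cuntz below a prescribed non-zero element. Then
$\wt\Psi(x)-x$ is close to
\[
(\Psi(b)-b)+(\Psi(z)-z)\wt\Psi(w)+z(\wt\Psi(w)-w).
\]
As $\Psi$ lifts $\iota_B$, the first two terms lie in the right ideal
$[0]_C$. The third lies in $zC_\infty$. So
$\wt\Psi(x)-x\in[[0]_C]_B=[0]_C$ by Lemma \ref{transfer}. Applying this
to $x^*$ as well proves \eqref{over}.

By \eqref{over} and Proposition \ref{same}, $\wt\Psi$ maps $E_B$ into
$E_A$, and $\wt\Psi\Phi$ is a lift of $\iota_A$. Put
\[
\delta=[\wt\Psi\Phi,c_A]\in KK(A,N_A).
\]
Since $\wt\Psi c_B=\Psi$, the image of $\delta$ in $KK(A,E_A)$ is
$[\Psi]\circ\kappa-[c_A]=0$. By Proposition \ref{lifts}~(2) there is a
lift $\Psi'$ of $\iota_B$ with $[\Psi',\Psi]=-\delta\circ\kappa^{-1}$.
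This class vanishes in $KK(B,E_A)$, so $\Psi'$ is good. Write
$\Psi'=(\Ad w_n\circ\psi)_n$.

By \eqref{over}, the restrictions of $\wt\Psi'$ and $\wt\Psi$ to $E_B$
agree modulo $N_A$. Hence \eqref{product} gives
\[
[\wt\Psi'\Phi,c_A]=[\wt\Psi'\Phi,\wt\Psi\Phi]+\delta
=[\Psi',\Psi]\circ\kappa+\delta=0.
\]
By Proposition \ref{lifts}~(3), $\wt\Psi'\Phi$ is unitarily equivalent
to $c_A$. It is represented by unitary conjugates of $\psi\phi$, and so
$\psi\phi\approx\id_A$.

Now exchange the roles of $A$ and $B$ and start from the good lift
$\Psi'$. We get $\phi':A\to B$ with $\phi'\psi\approx\id_B$. Then
\[
\phi\psi\approx\phi'\psi\phi\psi\approx\phi'\psi\approx\id_B.
\]
By Elliott's intertwining argument (\cite[Section 2.3]{R}), $\phi$ is
approximately unitarily equivalent to an isomorphism.
\end{proof}

\begin{thm}\label{main}
Let $A$ and $B$ be stable, separable, simple, nuclear and
non-elementary $C^*$-algebras. The following are equivalent.
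\begin{enumerate}
\item $A$ is isomorphic to $B$.
\item There are an isomorphism $\theta:\wh A\to\wh B$ and an invertible
$\kappa\in KK(A,B)$ such that $[\iota_B]\circ\kappa=[\theta\iota_A]$ in
$KK(A,\wh B)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1)$\Rightarrow$(2) holds because the completion is canonical.

Assume (2). If the completions are zero, then $A$ and $B$ are purely
infinite and the Kirchberg--Phillips theorem applies. Otherwise
$\theta(A)$ and $B$ are large in $C=\wh B$ by Lemma \ref{dominate}. The
equality in $KK(A,C)$ implies the corresponding equality in
$KK(A,\wh C)$, so Theorem \ref{large} applies.
\end{proof}

\begin{cor}
Let $A\subset B$ be unital separable nuclear algebras in $\cS_0$. If
$A$ is large in $B$ and the inclusion is a $KK$-equivalence, then
$A\cong B$.
\end{cor}
\begin{proof}
Apply the proof of Theorem \ref{large} to
$A\otimes\K\subset B\otimes\K=C$, taking the inclusion as the good lift
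$\Phi$. We get an isomorphism $\alpha:A\otimes\K\to B\otimes\K$ which is
approximately unitarily equivalent to the inclusion. Then
$\alpha(1\otimes e_{11})$ is Murray--von Neumann equivalent to
$1\otimes e_{11}$, and the corners are isomorphic.
\end{proof}

\section{$\cZ$-stable $C^*$-algebras}

In this section \emph{classifiable} means unital, separable, simple,
nuclear, finite, $\cZ$-stable and satisfying the UCT. Such algebras
have strict comparison.

We use the following result (\cite[Theorem B]{CGSTW}). Let $D$ be a
unital separable nuclear algebra satisfying the UCT, and let $B$ be
classifiable. Then unital monomorphisms $D\to B$, up to $\approx$,
correspond bijectively to those morphisms of the total invariant
$(\underline K,\overline K{}_1^{\mathrm{alg}},\Aff T)$ which send traces
of $B$ to faithful traces of $D$. It is also shown there that any
morphism of unital $K$-theory and traces which respects the pairing
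extends to the total invariant.

\begin{lem}\label{tracelarge}
Let $\phi:A\to B$ be a unital homomorphism between classifiable
algebras which induces a bijection on tracial states. Then there is a
monomorphism $A\to B$ with large image.
\end{lem}
\begin{proof}
Regard $A$ as a subalgebra of $B$. Let $F\subset A$ and $G\subset B$ be
finite and let $\ep>0$. We first find a unitary $u\in B$ and a positive
contraction $g\in A$ such that
\begin{equation}\label{step}
\lVert[u,a]\rVert<\ep,\qquad d_\tau(g)<\ep,\qquad
\dist((1-g)u^*bu,A)<\ep
\end{equation}
for all $a\in F$, $\tau\in T(A)$ and $b\in G$.

Put $D=\{f\in C([0,1],B)\mid f(0)\in A\}$. The inclusion of $A$ into $D$
as constant functions is a homotopy equivalence. Take $k\in\cZ_+$ with
spectrum $[0,1]$ whose spectral measure gives mass less than $\ep$ to
$[0,1/2]$. Take an isomorphism $\chi:B\otimes\cZ\to B$ such that
$\chi(\cdot\otimes1)\approx\id_B$ and $\chi(b\otimes1)$ is very close to
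$b$ for $b\in F\cup G$. Define a unital monomorphism $\gamma:D\to B$ by
restricting the map $f\otimes b\mapsto\chi(b\otimes f(k))$.

We have $\underline K(D)\cong\underline K(A)$, and
$\overline K{}_1^{\mathrm{alg}}(D)$ is the pushout of
$\overline K{}_1^{\mathrm{alg}}(A)$ and $\Aff T(D)$ over $\Aff T(A)$. So
there is a morphism from the total invariant of $D$ to that of $A$
which is the identity on the invariant of $A$ and equals
$\Aff T(\phi)^{-1}\circ\Aff T(\gamma)$ on $\Aff T(D)$. Its composition
with the invariant of $\phi$ is the invariant of $\gamma$. By the
theorem quoted above, there is $\rho:D\to A$ with $\rho|A\approx\id_A$
and $\phi\rho\approx\gamma$. We may assume that $\rho(a)$ is very close
to $a$ for $a\in F$.

Let $f:[0,1]\to[0,1]$ be continuous with $f(0)=0$ and $f=1$ on
$[1/2,1]$. Choose $u$ so that $u^*\gamma(d)u$ is very close to $\rho(d)$
for $d\in F\cup\{f\}\cup fG$, and put $g=\rho(1-f)$. The first two
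conditions of \eqref{step} hold. For $b\in G$, the element
$(1-g)u^*bu$ is close to $u^*\gamma(f)bu$, hence to $u^*\gamma(fb)u$,
and hence to $\rho(fb)\in A$. This proves \eqref{step}.

Let $(b_i)$ be dense in $B$. Applying \eqref{step} repeatedly, we get
unitary conjugates $\phi_n$ of $\phi$, positive contractions $g_n\in A$
with $d_\tau(g_n)<1/n$ for all $\tau$, and $a_{n,i}\in A$ such that
\[
\lVert(1-\phi_n(g_n))b_i-\phi_n(a_{n,i})\rVert<1/n\qquad(i\leq n).
\]
At each stage $\phi_{n+1}$ can be taken as close as we like to $\phi_n$
on any finite set. So we may arrange that $(\phi_n)$ converges
pointwise to a monomorphism satisfying the same inequalities with
$2/n$. Strict comparison in $A$ gives (L2) for its image, and strict
comparison in $B$ gives (L1).
\end{proof}

\begin{thm}\label{traces}
Let $A$ and $B$ be classifiable. Then $\wh A\cong\wh B$ if and only if
$T(A)$ and $T(B)$ are affinely homeomorphic.
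\end{thm}
\begin{proof}
If $g$ is a positive contraction with $g\otimes1_m\precsim1$, then
$\lvert\tau(gx)\rvert\leq\lVert x\rVert/m$ for any tracial state $\tau$.
It follows that $\lim_n\tau(x_n)$ exists for $(x_n)_n\in E_A$ and
$\tau\in T(A)$, and that it defines the only tracial extension of
$\tau$ to $\wh A$. So $T(\wh A)\cong T(A)$, which proves necessity.

Conversely, identify $T(A)$ and $T(B)$ with a simplex $\Delta$. Take a
countable dense subgroup of $\Aff\Delta$ containing the images of
$K_0(A)$ and $K_0(B)$. With the strict ordering it is the $K_0$-group of
a unital simple AF algebra $C$ with $T(C)=\Delta$. There are unital
homomorphisms from $A$ and $B$ to $C$ inducing the identity on
$\Delta$. By Lemma \ref{tracelarge} and Proposition \ref{same},
$\wh A\cong\wh C\cong\wh B$.
\end{proof}

\section{Large extensions with prescribed $K$-theory}

We now adjoin to $A$ elements which are singular at a single pure
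state. The construction is inspired by Putnam's excision theorem
\cite{Pu} and by the orbit breaking constructions of \cite{DPS}.

\begin{thm}\label{range}
Let $A\in\cS_0$ be separable and nuclear, and let $X$ be a separable
nuclear $C^*$-algebra. There are a separable simple nuclear algebra $B$
with $A\subset B\subset\wh A$ and a class $j\in KK(X,B)$ with the
following properties. The inclusion $i:A\to B$ and $j$ together form a
$KK$-equivalence from $A\oplus X$ to $B$, and $j$ vanishes in
$KK(X,\wh A)$.
\end{thm}
\begin{proof}
\emph{Construction.} We may assume $X\neq0$. The suspension $SX$ is
quasidiagonal by \cite{Vo}. So it is the quotient by
$\bigoplus M_{n_k}$ of a subalgebra $Y\subset\prod M_{n_k}$ containing
$\bigoplus M_{n_k}$. Put
\[
P=C_0\bigl((0,1],\textstyle\prod M_{n_k}\bigr),\quad
I=C_0\bigl((0,1],\bigoplus M_{n_k}\bigr),\quad
P_1=I+C_0((0,1),Y).
\]
We replace $X$ by $P_1/I=S^2X$, which is non-unital. The algebra $P_1$
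is nuclear and $I$ is contractible, so the quotient map $p:P_1\to X$ is
a $KK$-equivalence. For $x=(x_k)_k\in P$, let $x^{(m)}$ be obtained by
replacing $x_k$ with zero for $k<m$.

Let $\omega$ be a pure state of $A$ with GNS triple $(\pi,H,\xi)$. By
excision \cite{AAP} there is a positive contraction $h\in A$ with
$\omega(h)=1$ and $\lVert h^n(a-\omega(a))h^n\rVert\to0$ for all
$a\in A$. Since $A$ is non-elementary, $1$ is not isolated in the
spectrum of $h$. Functional calculus therefore gives positive
contractions $e_m\in A$ and mutually orthogonal non-zero hereditary
subalgebras $D_k\subset\ker\omega$ such that $e_me_{m+1}=e_{m+1}$,
$\omega(e_m)=1$, $e_k$ acts as the unit on $D_k$, and
\[
\ep_m(a)=\lVert e_m(a-\omega(a))e_m\rVert\to0\qquad\forall a\in A.
\]
The sequence $(e_m)$ is coinitial. Indeed, for non-zero $a\in A_+$
choose $z$ with $\omega(z^*az)=1$. Then
$e_m^{1/2}z^*aze_m^{1/2}\geq e_m/2$ for large $m$.

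Each $D_k$ is simple and non-elementary, so by Glimm's lemma there are
monomorphisms $\sigma_k:C_0((0,1],M_{n_k})\to D_k$. Since $(e_m)$ is
coinitial, the formula
\[
\sigma(x)=q\Bigl(\bigl(\textstyle\sum_{k\leq n}\sigma_k(x_k)\bigr)_n\Bigr)
\]
defines a homomorphism $\sigma:P\to\wh A$. It maps the essential ideal
$I$ injectively into $A$, so it is injective. For $a\in A$ and
$x,y\in P$,
\begin{equation}\label{excise}
\lVert\sigma(x^{(m)})(a-\omega(a))\sigma(y^{(m)})\rVert
\leq\ep_m(a)\lVert x\rVert\lVert y\rVert.
\end{equation}
Put $B=C^*(A,\sigma(P_1))$ and $j=[\sigma|P_1]\circ[p]^{-1}$. By Lemma
\ref{dominate}, $B$ is simple. Since $P$ is contractible, $j$ vanishes
in $KK(X,\wh A)$.

\emph{Nuclearity.} Let $\Pi$ be a factor representation of $B$, and put
$M=\Pi(B)''$ and $M_0=\Pi(A)''$. The strong limit $e$ of $\Pi(e_m)$ is a
projection in $M_0$ with $eM_0e=\C e$. For $x\in P_1$ the orthogonal
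sums $\Pi\sigma(x-x^{(m)})$ converge strongly in $M_0$. So the strong
limits $\hat x=\lim_m\Pi\sigma(x^{(m)})$ define a homomorphism
$P_1\to eMe$, and $M$ is generated by $M_0$ and the elements $\hat x$.

If $e=0$, then $M=M_0$ is injective. Otherwise $eMe$ is generated by
$e$ and the elements $\hat x$, so it is injective, and hence so is the
factor $M$. Thus $B$ is nuclear.

\emph{Cutting off the singular part.} Let $T=[1,\infty)\times[0,1]$.
Let $\Omega$ be the algebra of bounded functions $T\to B$ modulo those
tending to zero as $t\to\infty$, uniformly in the second variable $u$.
It contains $B$ as the constant functions.

A \emph{profile} is a function $\lambda:T\to[0,1]^\N$ each of whose
values is eventually $0$ or eventually $1$. It defines a homomorphism
$\sigma_\lambda:P_1\to\Omega$, whose value at $x$ and $(t,u)$ is the
image under $\sigma$ of the element with components
$s\mapsto x_k(\lambda_k(t,u)s)$. We call $\lambda$ a \emph{head} if
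$\lambda_k(t,u)=1$ for $k<\lfloor t\rfloor$, and a \emph{tail} if
$\lambda_k(t,u)=0$ for $k<\lfloor t\rfloor$. Profiles $\lambda,\mu$ are
\emph{disjoint} if $\lambda_k\mu_k=0$ for all $k$.

Let $\mu$ be a tail. Then $\sigma_\mu$ kills $I$, and \eqref{excise}
gives $\sigma_\mu(x)a\sigma_\mu(y)=\omega(a)\sigma_\mu(xy)$. So there is
a homomorphism $\Gamma_\mu:\K(H)\otimes X\to\Omega$ with
\[
\Gamma_\mu\bigl(\lvert\pi(a)\xi\rangle\langle\pi(b)\xi\rvert
\otimes p(x)\bigr)=a\sigma_\mu(x)b^*.
\]
Write $\pi_1(x)$ for the strong sum $\sum_k\pi(\sigma_k(x_k))$. If
$\lambda$ is a head disjoint from $\mu$, then \eqref{excise} shows that
$\sigma_\lambda(x)a\sigma_\mu(y)=\lim_m\sigma(x-x^{(m)})a\sigma_\mu(y)$.
Hence, for $z\in\K(H)\otimes X$,
\begin{equation}\label{action}
a\Gamma_\mu(z)=\Gamma_\mu((\pi(a)\otimes1)z),\qquad
\sigma_\lambda(x)\Gamma_\mu(z)=\Gamma_\mu((\pi_1(x)\otimes1)z).
\end{equation}

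Let $\lambda^\sharp$ be the indicator function of $k<\lfloor t\rfloor$,
and put $\mu^\sharp=1-\lambda^\sharp$. Then
$\sigma=\sigma_{\lambda^\sharp}+\sigma_{\mu^\sharp}$, and
$\Gamma_{\mu^\sharp}$ is injective. Let $L$ be its range and put
$B_0=C^*(A,\sigma_{\lambda^\sharp}(P_1))$.

By \eqref{action}, $B_0$ normalizes $L$ and acts on it by multipliers
in $B(H)\otimes1$. Since $X$ is non-unital, $B_0\cap L=0$. Also
$B+L=B_0+L$, and $B\cap L$ is an ideal of $B$ not containing $A$, so it
is zero. We thus get an isomorphism $\rho:B\to B_0$ with
$b-\rho(b)\in L$. Extend $\pi$ to $B$ by the action of $\rho(b)$ on $L$,
and put
\[
d(b)=\Gamma_{\mu^\sharp}^{-1}(b-\rho(b))\in\K(H)\otimes X.
\]
Then $\pi\otimes1+d$ is a homomorphism into the multiplier algebra of
$\K(H)\otimes X$, and we obtain a class
$\beta=[\pi\otimes1+d,\pi\otimes1]\in KK(B,X)$.

We have $d|A=0$, so $\beta\circ[i]=0$. Also
$d(\sigma(x))=\lvert\xi\rangle\langle\xi\rvert\otimes p(x)$ and
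$\pi_1(x)\xi=0$, so $\beta\circ j=1$.

Any head $\lambda$ equals $\lambda^\sharp+\mu$ for a tail $\mu$ disjoint
from $\lambda^\sharp$. By \eqref{action},
$\rho_\lambda=\rho+\Gamma_\mu d$ is a homomorphism $B\to\Omega$. It is
the identity on $A$ and satisfies $\rho_\lambda\sigma=\sigma_\lambda$.

\emph{The $KK$-type.} Put
\[
\lambda_k(t)=\min\{1,(t-k)_+\},\qquad\mu_k(t)=\min\{1,(k-t)_+\}.
\]
These are a head and a tail, disjoint and continuous in $t$. The
elements of $P$ are equicontinuous families. So $r=\rho_\lambda$ is an
asymptotic morphism from $B$ to $A$ which is the identity on $A$, and
$\Gamma=\Gamma_\mu$ is an asymptotic morphism from $\K(H)\otimes X$ to
$B$.

By \eqref{action}, $(b,z)\mapsto r(b)+\Gamma(z)$ is an asymptotic
morphism on the split extension of $B$ by $\K(H)\otimes X$ defined by
$\pi\otimes1$. Its compositions with the splittings $b\mapsto(b,0)$ and
$b\mapsto(b,d(b))$ are $ir$ and $\rho_{\lambda+\mu}$. The head
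$u+(1-u)(\lambda+\mu)$ gives a homotopy from $\rho_{\lambda+\mu}$ to
$\id_B$. Since $E$-theory and $KK$-theory agree for separable nuclear
algebras,
\[
1_B=[i]\circ[r]+[\Gamma]\circ\beta.
\]
Composing with $j$ gives $[\Gamma]=j-[i]\circ[r]\circ j$. Therefore
$([i],j)\in KK(A\oplus X,B)$ has a right inverse. Its composition with
$([r],\beta)\in KK(B,A\oplus X)$ is triangular with identities on the
diagonal, so it also has a left inverse.
\end{proof}

\begin{cor}
Let $A\in\cS_0$ be separable and nuclear.
\begin{enumerate}
\item Up to stable isomorphism, an algebra $B$ as in Theorem
\ref{range} depends only on $A$ and the $KK$-equivalence class of $X$.
If $X$ is $KK$-equivalent to zero, then $B\otimes\K\cong A\otimes\K$.
\item There are continuum many separable simple nuclear algebras with
completion $\wh A$, no two of which are stably isomorphic.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Two such algebras are large in $\wh A$ by Lemma \ref{dominate}. The
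$KK$-equivalences with $A\oplus X$ give a $KK$-equivalence between them
which is compatible with the inclusions into $\wh A$. Stabilize and
apply Theorem \ref{large}. If $X$ is $KK$-equivalent to zero, then $A$
itself is such an algebra.

(2) Each $B$ has completion $\wh A$ by Proposition \ref{same}. We can
arrange $K_0(B)\cong K_0(A)\oplus G$ for any subgroup $G\subset\Q$.
There are continuum many isomorphism types of such $G$, and a countable
group has only countably many of them as direct summands.
\end{proof}

\begin{rem}
The corollary applies in particular to the algebras of higher stable
rank in \cite{V} and to the nuclear algebra with a finite and an
infinite projection in \cite{R03}. For these algebras too, the
extension $B$ is independent, up to stable isomorphism, of the pure
state and of all other choices made in its construction.
\end{rem}

\end{document}
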